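# Condensers with Optimal Seed Length from Monotone Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study explicit bipartite graphs with $2^n$ left vertices and $2^m$ right vertices whose left degree depends only on the ratio $n/m$. For every $\varepsilon>0$, we construct such graphs of degree $O_\varepsilon(1)\cdot(n/m)^{O(1)}$ in which every left set $S$ has at least $\min\{|S|,2^m\}^{1-\varepsilon}$ neighbors. The degree is optimal up to the exponent, and it is constant when the two sides are polynomially related.

It follows that an $n$-bit source of min-entropy $k$ can be condensed to $k$ bits of min-entropy $(1-\varepsilon)k$ with a seed of length $O(\log(n/k))+O_\varepsilon(1)$. This holds for every $k$ above a constant. Earlier condensers with a constant seed kept almost all of the entropy only for $k=\Omega(n)$.

The main ingredient is a linear condenser. It arranges the input in a table using increasing maps, and outputs the Hamming syndrome of each column.

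## 1 Introduction

A list of maps $\Gamma_1,\dots,\Gamma_D:\{0,1\}^n\to\{0,1\}^m$ defines a bipartite graph of left degree $D$, in which $x$ is joined to each $\Gamma_s(x)$. It also defines a *condenser*, which shortens a weak random source $X$ to $\Gamma_s(X)$ for a random seed $s$.

For random maps, degree $O(n/m)$ is enough for every set of size up to $2^{m/2}$ to expand almost perfectly. In particular, a constant degree suffices when $m=\beta n$ for a fixed $\beta>0$. Graphs in this regime underlie constant-time hashing [Sie04] and local cryptographic primitives, and their explicit construction is a long-standing problem (see [AK19]). This leads to the following question:

> *How much entropy can explicit maps preserve, if their number may depend only on $n/m$?*

Projecting to a random block of $m$ coordinates keeps an $m/n$ fraction of the entropy. The lossless condensers of Guruswami, Umans and Vadhan [GUV09] keep all of it, but have degree polynomial in $n$ even for $m=n/2$. The constant-degree lossless expanders of Capalbo et al. [CRVW02] remove only $O(1)$ bits.

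Condensers based on sum-product estimates [BKSSW10, Raz05, Zuc07] have constant degree for sources of entropy $k=\Omega(n)$. For smaller $k$ one iterates them $O(\log(n/k))$ times. Each round is only guaranteed to keep a constant fraction of the entropy, so the guaranteed fraction tends to zero with $k/n$.

**Our results.** We show that a $1-\varepsilon$ fraction can be kept, by a single list of maps, for sets of every size. Below, $H$ denotes Shannon entropy and $s$ is uniform in $\{1,\dots,D\}$.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. For every $\varepsilon\in(0,1)$ there are $D_\varepsilon$ and $m_\varepsilon$ such that, for all $n\ge m\ge m_\varepsilon$, there are $D\le D_\varepsilon\,(n/m)^C$ maps $\Gamma_1,\dots,\Gamma_D:\{0,1\}^n\to\{0,1\}^m$, computable in time $\mathrm{poly}(n)$, satisfying*
$$\mathbb E_s\,H(\Gamma_s(X))\ \ge\ (1-\varepsilon)\cdot\min\{\log|S|,\,m\}$$
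*whenever $X$ is uniform on a nonempty set $S\subseteq\{0,1\}^n$. In particular, every set $S$ has at least $\min\{|S|,2^m\}^{1-\varepsilon}$ neighbors.*

**Corollary 1.2.** *For every $\varepsilon\in(0,1)$ and all $n\ge k\ge k_\varepsilon$, there is an explicit condenser from $n$ bits to $k$ bits with seed length $O(\log(n/k))+O_\varepsilon(1)$ and the following guarantee. On any source of min-entropy $k$, the output is, on average over the seed, $\varepsilon$-close to having min-entropy $(1-\varepsilon)k$.*

Both statements rest on the next theorem. It gives linear maps and polynomial dependence on all parameters, provided the output is somewhat longer than the entropy.

**Theorem 1.3.** *There is an absolute constant $C$ with the following property. Let $1\le k\le m\le n$ be integers and let $\varepsilon\in(0,1)$ satisfy $m\ge(2/\varepsilon)^Ck$. In time $\mathrm{poly}(n)$ one can output $D\le(n/k)^C$ linear maps $L_1,\dots,L_D:\mathbb F_2^n\to\mathbb F_2^m$ such that*
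$$\mathbb E_s\,H(X\mid L_sX)\ \le\ \varepsilon\cdot H(X)$$
*whenever $X$ is uniform on a set of size at most $2^k$.*

The loss is relative to $H(X)$, however small $H(X)$ is compared with $k$. For $m=\beta n$ we get $(2/\varepsilon\beta)^{O(1)}$ matrices that work for all sets of size up to $2^{\Omega_{\varepsilon,\beta}(n)}$.

**Remark 1.4.** Any construction needs $D>n/m-1$, so the degree in Theorem 1.1 is optimal up to the exponent $C$ (Section 7). Our graphs are not lossless. They guarantee $|S|^{1-\varepsilon}$ neighbors rather than $(1-\varepsilon)D|S|$, and we do not solve the lossless problem of [AK19]. Section 7 also shows that a constant number of linear maps cannot solve it.

**Our techniques.** We split the input into $r$ segments and write each segment along one row of a table, with gaps chosen by an increasing map. We then reveal the table column by column.

Since the maps are increasing, each row is revealed in its original order, whatever the seed. The cost of predicting a bit from the earlier bits of its own segment therefore does not depend on the seed. For a source of low entropy, few positions in each row are expensive. An expansion property of the maps ensures that expensive positions from different rows rarely share a column. A column with only one expensive position can be recovered at almost no cost from its Hamming syndrome.

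**Other related work.** Dvir and Shpilka [DS11] showed that monotone expanders give dimension expanders, by following the leading positions of the vectors in a subspace. Our argument extends that idea from subspaces to arbitrary sets.

Monotone expanders were constructed by Bourgain and Yehudayoff [BY13] from Möbius maps close to the identity; see also [BISG17]. We use maps of the same kind. Because we need polynomial bounds, we derive their expansion from the spectral gap of Hecke operators, a tool used for distributing points by Lubotzky, Phillips and Sarnak [LPS86].

The closest earlier condensers are those of Li and Zhong [LZ24], who combined dimension expanders with the polynomial Freiman–Ruzsa theorem to get linear somewhere condensers. Li [Li26] gives a linear strong condenser with constant seed at constant entropy rate. Cohen, Doron and Goldgraber [CDG26] give condensers with short seeds for affine sources. Analyzing a condenser through a predictor goes back to [TUZ07]. Our treatment of the largest sets uses Raz's condenser [Raz05], applied repeatedly in the manner of [WZ99].

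## 2 Preliminaries and Notation

Logarithms are to base 2, and $[\ell]=\{0,\dots,\ell-1\}$. A list of maps may contain repetitions, and expectations over a list are uniform.

### 2.1 Entropy

We use the chain rule and the following form of Gibbs' inequality. If $R(\cdot\mid v)$ is a probability distribution for each value $v$ of $V$, then
$$H(Y\mid V)\ \le\ \mathbb E\log\frac1{R(Y\mid V)}. \tag{1}$$

The image of a uniform distribution need not be uniform, so we work with a larger class of sources.

**Definition 2.1.** A random variable is *$k$-granular* if every value in its support has probability at least $2^{-k}$.

The uniform distribution on a set of size at most $2^k$ is $k$-granular. So is every function of a $k$-granular variable.

### 2.2 Faithful Lists

**Definition 2.2.** A list $\mathcal L$ of linear maps on $\mathbb F_2^n$ is *$(k,\varepsilon)$-faithful* if $\mathbb E_{L\in\mathcal L}H(X\mid LX)\le\varepsilon H(X)$ for every $k$-granular $X$ on $\mathbb F_2^n$.

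**Fact 2.3.** *If $\mathcal L$ is $(k,\varepsilon)$-faithful and $\mathcal L'$ is $(k,\varepsilon')$-faithful on the range space of $\mathcal L$, then the list of all products $L'L$ is $(k,\varepsilon+\varepsilon')$-faithful.*

*Proof.* We have $H(X\mid L'LX)=H(X\mid LX)+H(LX\mid L'LX)$. For each $L$, the variable $LX$ is $k$-granular and has entropy at most $H(X)$. ∎

We freely pad inputs and outputs with zeros.

## 3 Proof Overview: Two Rows and a Subspace

We first look at a case in which the role of monotonicity is easy to see. Let $S$ be a $k$-dimensional space of pairs $(x^1,x^2)\in\mathbb F_2^\ell\times\mathbb F_2^\ell$, and let $\varphi_1,\varphi_2:[\ell]\to[4\ell]$ be strictly increasing. Write $x^a_i$ in position $\varphi_a(i)$ of row $a$, fill the other positions with zeros, and let $L$ output the sum of the two rows.

**Leading positions.** Let $A_a$ be the set of positions that occur as the first nonzero position of some $x^a$, for $x\in S$. Then $|A_a|\le k$, and $A_a$ does not depend on the maps.

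A nonzero vector in $S\cap\ker L$ has two equal rows. Its first nonzero column therefore lies in both $\varphi_1(A_1)$ and $\varphi_2(A_2)$. Hence
$$\dim(S\cap\ker L)\ \le\ |\varphi_1(A_1)\cap\varphi_2(A_2)|.$$
So we want a short list of increasing maps under which two small sets rarely overlap. We construct one in Section 4. With $r$ rows in place of two, the output becomes much shorter than the input.

**From subspaces to sets.** For a general source, we replace leading positions by the costs
$$e^a_i(x)=-\log\Pr[X^a_i=x^a_i\mid X^a_{<i}=x^a_{<i}].$$
These vary with $x$, but they still do not depend on the maps, and their sum along a row is at most $k$.

Two difficulties arise, both visible when $X$ is a random vector of weight one. First, almost every position has a tiny positive cost, so we cannot afford any fixed loss per column. Second, one position has a very large cost, and its location cannot be foreseen.

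We handle both with a predictor that ignores one entry of the column, without knowing which one to ignore. Up to a small multiple of the total cost, its loss is governed by the *second* largest cost in the column (Lemma 5.2). That is the quantity which the increasing maps control.

## 4 Monotone Maps

The goal of this section is the following result.

**Theorem 4.1.** *There is an absolute constant $c_0>0$ with the following property. Given integers $r\ge2$, $\ell\ge1$ and $\lambda\in(0,1)$, one can compute in time $\mathrm{poly}(r,\ell,1/\lambda)$ a list of $(r/\lambda)^{O(1)}$ tuples $(\varphi_1,\dots,\varphi_r)$ of strictly increasing maps $[\ell]\to[4\ell]$. For all $a\ne b$ and all $A,B\subseteq[\ell]$ of size at most $c_0\lambda\ell$, these satisfy*
$$\mathbb E\,|\varphi_a(A)\cap\varphi_b(B)|\ \le\ \lambda\,(|A|+|B|).$$

We prove a mixing inequality on the group $SL_2(\mathbb R)$, transfer it to the real line, and then discretize.

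### 4.1 Hecke Operators

Let $G=SL_2(\mathbb R)$ and $\Lambda=SL_2(\mathbb Z)$. Normalize the Haar measure $\mu$ so that $\Lambda\backslash G$ has volume one. For a prime $p$, let
$$M_p=\{\,Z/\sqrt p\ :\ Z\in\mathbb Z^{2\times2},\ \det Z=p\,\}\subseteq G.$$
This set is a union of $p+1$ cosets $\Lambda\gamma$. The Hecke operator is
$$T_pf(\Lambda g)=\frac1{p+1}\sum_{\gamma\in\Lambda\backslash M_p}f(\Lambda\gamma g).$$

**Theorem 4.2** (see [COU01, GM03]). *There are absolute constants $\kappa>0$ and $C_H$ such that $\|T_pf-\int f\|_2\le C_H\,p^{-\kappa}\|f\|_2$ for every prime $p$ and every $f\in L^2(\Lambda\backslash G)$.*

**Corollary 4.3.** *For every compact $\Omega\subseteq G$ there is $C_\Omega$ such that, for all primes $p$ and all measurable $E,F\subseteq\Omega$,*
$$\Big|\frac1{p+1}\sum_{\gamma\in M_p}\mu(E\cap\gamma F)-\mu(E)\mu(F)\Big|\ \le\ C_\Omega\,p^{-\kappa}\sqrt{\mu(E)\mu(F)}.$$

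*Proof.* Put $f_E(\Lambda g)=\sum_{\omega\in\Lambda}\mathbf 1_E(\omega g)$, and define $f_F$ in the same way. Then $\int f_E=\mu(E)$. Also $f_E$ is bounded by the finite number $w=|\Lambda\cap\Omega\Omega^{-1}|$, so $\|f_E\|_2^2\le w\,\mu(E)$. The same holds for $F$. Unfolding the integral gives
$$\langle T_pf_E,f_F\rangle=\int_F T_pf_E(\Lambda g)\,d\mu(g)=\frac1{p+1}\sum_{\gamma\in M_p}\mu(E\cap\gamma F).$$
Now apply Theorem 4.2 and Cauchy–Schwarz. ∎

### 4.2 Mixing on the Line

A matrix $g\in G$ acts on the line by $g(x)=(g_{11}x+g_{12})/(g_{21}x+g_{22})$. Let $U\subseteq G$ consist of the matrices whose entries are all within $1/10$ of those of the identity. For $\gamma\in U$ and $x\in[0,1]$,
$$0.8\le\gamma_{21}x+\gamma_{22}\le1.2,\qquad \tfrac12\le\gamma'(x)\le2,\qquad -\tfrac12\le\gamma(x)\le\tfrac32. \tag{2}$$

Let $\Phi_p=M_p\cap U$. This set has $O(p^2)$ elements and can be listed in time $\mathrm{poly}(p)$. Its elements act by maps with rational coefficients, since the factor $\sqrt p$ cancels. We write $\operatorname{Leb}$ for Lebesgue measure.

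**Lemma 4.4.** *There are absolute constants $p_0$ and $C_1$ with the following property. For every prime $p\ge p_0$, the set $\Phi_p$ is nonempty, and for all measurable $A\subseteq[-1,2]$ and $B\subseteq[0,1]$,*
$$\mathbb E_{\gamma\in\Phi_p}\operatorname{Leb}(B\cap\gamma^{-1}A)\ \le\ C_1\Big(\operatorname{Leb}(A)\operatorname{Leb}(B)+p^{-\kappa}\sqrt{\operatorname{Leb}(A)\operatorname{Leb}(B)}\Big).$$

*Proof.* We first bound $|\Phi_p|$ from below. Fix a compact neighborhood $U_0$ of the identity with $U_0U_0^{-1}\subseteq U$. The sets $U_0$ and $\gamma U_0$ can meet only if $\gamma\in U$. For large $p$, Corollary 4.3 thus gives
$$|\Phi_p|\cdot\mu(U_0)\ \ge\ \sum_{\gamma\in M_p}\mu(U_0\cap\gamma U_0)\ \ge\ \tfrac12(p+1)\,\mu(U_0)^2. \tag{3}$$

On the set $g_{22}\neq0$, use the coordinates $x=g(0)=g_{12}/g_{22}$, $g_{21}$ and $g_{22}$. Haar measure is proportional to $dg_{12}\,dg_{21}\,dg_{22}/|g_{22}|$. In our coordinates it is therefore $\mu_0\,dx\,dg_{21}\,dg_{22}$ for a constant $\mu_0>0$. Define
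$$\widetilde A=\{g:\ g(0)\in A,\ |g_{21}|\le2,\ \tfrac12\le g_{22}\le3\},\qquad \widetilde B=\{g:\ g(0)\in B,\ |g_{21}|\le1,\ 1\le g_{22}\le2\}.$$
These lie in a fixed compact set. Their measures are $10\mu_0\operatorname{Leb}(A)$ and $2\mu_0\operatorname{Leb}(B)$.

Let $\gamma\in U$, and let $g\in\widetilde B$ have $x=g(0)\in\gamma^{-1}A$. We check that $\gamma g\in\widetilde A$. First, $(\gamma g)(0)=\gamma(x)\in A$. Next, $g_{11}=1/g_{22}+xg_{21}$ has absolute value at most 2. Hence, using (2),
$$|(\gamma g)_{21}|=|\gamma_{21}g_{11}+\gamma_{22}g_{21}|\le1.3,\qquad (\gamma g)_{22}=g_{22}(\gamma_{21}x+\gamma_{22})\in[0.8,\,2.4].$$
Since $\mu$ is left-invariant, it follows that
$$\mu(\widetilde A\cap\gamma\widetilde B)\ \ge\ 2\mu_0\operatorname{Leb}(B\cap\gamma^{-1}A).$$
Sum this over $\gamma\in\Phi_p$, bound the left side by Corollary 4.3, and divide by $|\Phi_p|$ using (3). ∎

### 4.3 Discretization: Proof of Theorem 4.1

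For $\gamma\in\Phi_p$ and $i\in[\ell]$, put
$$\varphi_\gamma(i)=\big\lfloor 2\ell\,\big(\gamma(i/\ell)+\tfrac12\big)\big\rfloor .$$
By (2), $\gamma$ increases by at least $1/(2\ell)$ on each interval $I_i=[i/\ell,(i+1)/\ell)$. Thus $\varphi_\gamma$ is strictly increasing and takes values in $[4\ell]$.

For $j\in[4\ell]$, let $J_j$ be the interval of length $3/\ell$ with left endpoint $j/(2\ell)-1/2$, intersected with $[-1,2]$. If $\varphi_\gamma(i)=j$, then (2) gives $\gamma(I_i)\subseteq J_j$. Given $A'\subseteq[4\ell]$ and $B\subseteq[\ell]$, apply Lemma 4.4 to the sets $\bigcup_{j\in A'}J_j$ and $\bigcup_{i\in B}I_i$. This yields
$$\mathbb E_{\gamma\in\Phi_p}|A'\cap\varphi_\gamma(B)|\ \le\ 3C_1\Big(\frac{|A'||B|}{\ell}+p^{-\kappa}\sqrt{|A'||B|}\Big). \tag{4}$$

Choose a prime $p\ge p_0$ of size $(2/\lambda)^{O(1)}$ with $6C_1p^{-\kappa}\le\lambda$, and set $c_0=1/(6C_1)$. Choose a prime $q$ between $\max\{r,|\Phi_p|\}$ and twice that number. List the elements of $\Phi_p$ cyclically as $(\gamma_t)_{t\in\mathbb F_q}$. A uniform $t$ selects each element with probability at most $2/|\Phi_p|$.

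Our list has one tuple for each $(u,v)\in\mathbb F_q^2$, given by $\varphi_a=\varphi_{\gamma_{u+av}}$. For $a\ne b$, the indices $u+av$ and $u+bv$ are independent and uniform. Fix the first of them, and apply (4) with $A'=\varphi_a(A)$. If $|A|,|B|\le c_0\lambda\ell$, we obtain
$$\mathbb E\,|\varphi_a(A)\cap\varphi_b(B)|\ \le\ 6C_1(c_0\lambda+p^{-\kappa})\sqrt{|A||B|}\ \le\ 2\lambda\sqrt{|A||B|}\ \le\ \lambda(|A|+|B|).\qquad∎$$

## 5 Linear Condensers

We first shorten the input by a factor of $\sqrt r$, using $r^{O(1)}$ maps.

**Theorem 5.1.** *There is an absolute constant $r_0$ with the following property. For all integers $n\ge r\ge r_0$, one can compute in time $\mathrm{poly}(n)$ a list of $r^{O(1)}$ linear maps $\mathbb F_2^n\to\mathbb F_2^{\lfloor n/\sqrt r\rfloor}$ that is $(n/r^{17},\,1/r)$-faithful.*

Let $h:\mathbb F_2^r\to\mathbb F_2^{\lceil\log(r+1)\rceil}$ be the linear map that sends the $a$-th unit vector to the binary expansion of $a$, for $1\le a\le r$. Two distinct strings with the same image under $h$ differ in at least three coordinates.

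> **Construction.** Let $\ell=\lceil n/r\rceil$, and let $(\varphi_1,\dots,\varphi_r)$ be a tuple from Theorem 4.1 with $\lambda=r^{-10}$. On input $x\in\mathbb F_2^n$:
>
> 1. Pad $x$ and split it into segments $x^1,\dots,x^r\in\mathbb F_2^\ell$.
> 2. Form an $r\times4\ell$ table with $x^a_i$ in row $a$ and column $\varphi_a(i)$, and zeros elsewhere. Call its columns $y_0,\dots,y_{4\ell-1}$.
> 3. Output $Lx=(h(y_0),\dots,h(y_{4\ell-1}))$.

The map $L$ is linear. Its output length is $4\ell\lceil\log(r+1)\rceil$, which is at most $n/\sqrt r$ when $r_0$ is large.

The analysis uses a lemma about a single column, which we prove in Section 5.2. For $\theta>0$, write $\min_\theta(e,e')$ for $\min(e,e')$ if this exceeds $\theta$, and for $0$ otherwise.

**Lemma 5.2 (Column Predictor).** *Let $Q_1,\dots,Q_r$ be distributions on $\mathbb F_2$. For $y\in\mathbb F_2^r$, define*
$$W(y)=\sum_{a=1}^r\ \prod_{b\ne a}Q_b(y_b),\qquad R(y)=\frac{W(y)}{\sum_{y':\,h(y')=h(y)}W(y')}.$$
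*Suppose all the numbers $e_a=-\log Q_a(y_a)$ are finite. Then for every $0<\theta\le1/r$,*
$$\log\frac1{R(y)}\ \le\ 2r^2\theta\sum_ae_a+\frac{2r}{\theta}\sum_{a<b}\min\nolimits_\theta(e_a,e_b).$$

### 5.1 Revealing the Table: Proof of Theorem 5.1

Let $X$ be $k$-granular with $k=n/r^{17}$, and put $\theta=r^{-5}$. For $x$ in the support of $X$, define
$$e^a_i(x)=-\log\Pr[X^a_i=x^a_i\mid X^a_{<i}=x^a_{<i}],\qquad \sigma_a(x)=\sum_{i\in[\ell]}e^a_i(x)=-\log\Pr[X^a=x^a].$$
These quantities do not depend on the tuple of maps. Each segment $X^a$ is $k$-granular, so
$$\sigma_a(x)\le k\quad\text{for every }x,\qquad \mathbb E\,\sigma_a(X)=H(X^a)\le H(X). \tag{5}$$

Fix a tuple, and let $Y_0,\dots,Y_{4\ell-1}$ be the columns of the table of $X$. They determine $X$. By the chain rule, and since dropping conditions cannot decrease entropy,
$$H(X\mid LX)\ \le\ \sum_{j\in[4\ell]}H\big(Y_j\mid Y_{<j},\,h(Y_j)\big). \tag{6}$$

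For column $j$ we choose distributions $Q_1,\dots,Q_r$ as follows.

- If $j=\varphi_a(i)$, let $Q_a$ be the law of $X^a_i$ given the realized value of $X^a_{<i}$.
- If $j$ is not in the image of $\varphi_a$, let $Q_a$ be the point mass at zero.

Because $\varphi_a$ is increasing, all of $X^a_{<i}$ lies in earlier columns. So each $Q_a$ is a function of $Y_{<j}$.

The predictor $R$ of Lemma 5.2 is a probability distribution on each fiber of $h$ that can occur. We may therefore apply (1) to each term of (6). Every position of every segment appears in exactly one column, so the lemma gives
$$H(X\mid LX)\ \le\ \mathbb E_{x\sim X}\Big[\,2r^2\theta\sum_a\sigma_a(x)+\frac{2r}\theta\sum_{a<b}K_{a,b}(x)\Big], \tag{7}$$
where
$$K_{a,b}(x)=\sum_{(i,i'):\ \varphi_a(i)=\varphi_b(i')}\min\nolimits_\theta\big(e^a_i(x),\,e^b_{i'}(x)\big).$$

Now fix $x$ and average over the tuple. For $t\ge0$, let $A^a_t=\{i:\ e^a_i(x)>\max(t,\theta)\}$. Then
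$$K_{a,b}(x)=\int_0^\infty|\varphi_a(A^a_t)\cap\varphi_b(A^b_t)|\,dt.$$
By (5), we have $|A^a_t|\le k/\theta=n/r^{12}$. This is at most $c_0\lambda\ell$ once $r_0\ge1/c_0$. The sets $A^a_t$ do not depend on the tuple, so Theorem 4.1 applies:
$$\mathbb E\,K_{a,b}(x)\ \le\ \lambda\int_0^\infty\big(|A^a_t|+|A^b_t|\big)\,dt\ \le\ \lambda\big(\sigma_a(x)+\sigma_b(x)\big).$$
Substituting into (7) and using (5), we get
$$\mathbb E_L\,H(X\mid LX)\ \le\ 2r^2\Big(\theta+\frac\lambda\theta\Big)\sum_aH(X^a)\ \le\ \frac4{r^2}\,H(X)\ \le\ \frac{H(X)}r.\qquad∎$$

### 5.2 The Column Predictor: Proof of Lemma 5.2

Reorder the coordinates so that $e_1\ge e_2\ge\dots\ge e_r$. Put $E=\sum_ae_a$ and $F=\sum_{a\ge2}e_a$. The term $a=1$ in the definition of $W$ gives $W(y)\ge2^{-F}$.

Let $\mathcal F$ be the fiber of $h$ containing $y$. For each $a$, deleting coordinate $a$ is injective on $\mathcal F$. Moreover, after this deletion every other member of $\mathcal F$ still differs from $y$ in at least two coordinates.

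*Case 1: $e_2>\theta$.* By injectivity, $\sum_{y'\in\mathcal F}\prod_{b\ne a}Q_b(y'_b)\le1$ for each $a$. Thus $\mathcal F$ has total weight at most $r$, and
$$\log\frac1{R(y)}\ \le\ \log r+F\ \le\ r+re_2\ \le\ \frac{2r}\theta\,e_2\ =\ \frac{2r}\theta\min\nolimits_\theta(e_1,e_2).$$

*Case 2: $e_2\le\theta$.* Here $F\le r\theta\le1$, so $W(y)\ge1/2$. Let $p_b=1-Q_b(y_b)$, and note that $p_b\le e_b\ln2$.

Under the product measure $\prod_{b\ne a}Q_b$, the probability of differing from $y$ in at least two coordinates is at most $\sum_{b<b'}p_bp_{b'}$. Hence the total weight $M$ of $\mathcal F\setminus\{y\}$ satisfies
$$M\ \le\ r\sum_{b<b'}p_bp_{b'}\ \le\ r\Big(\sum_bp_b\Big)\Big(\sum_{b\ge2}p_b\Big)\ \le\ r(\ln2)^2EF.$$
Therefore
$$\log\frac1{R(y)}=\log\Big(1+\frac M{W(y)}\Big)\ \le\ \frac{2M}{\ln2}\ \le\ 2rEF\ \le\ 2r^2\theta E.\qquad∎$$

### 5.3 Iteration: Proof of Theorem 1.3

We prove the stronger statement that the list is $(k,\varepsilon)$-faithful.

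Set $n_0=n$. As long as $n_i>m$, put $\rho_i=n_i/k$ and apply Theorem 5.1 to length $n_i$ with $r_i=\lfloor\rho_i^{1/17}\rfloor$. This gives a $(k,1/r_i)$-faithful list with output length $n_{i+1}=\lfloor n_i/\sqrt{r_i}\rfloor$. Our final list consists of all products of one map from each step.

At every step, $\rho_i>m/k\ge(2/\varepsilon)^C$. If $C\ge800$ is large enough, this implies $n_i\ge r_i\ge\max\{r_0,\rho_i^{1/20}\}$, so the theorem does apply. It also implies
$$n_{i+1}/k\ \le\ \rho_i^{39/40}\ \le\ 2^{-20}\rho_i.$$

The number of maps is thus at most $\big(\prod_i\rho_i\big)^{O(1)}\le(\rho_0^{40})^{O(1)}$, where the implied constant does not depend on $C$. This is at most $(n/k)^C$ for large $C$. By Fact 2.3, the loss parameter is at most
$$\sum_i\frac1{r_i}\ \le\ \sum_i\rho_i^{-1/20}\ \le\ 2\,(\varepsilon/2)^{C/20}\ \le\ \varepsilon.\qquad∎$$

## 6 Sets of All Sizes

Theorem 1.3 leaves a gap between the entropy and the output length. We close it with the following known condenser for constant entropy rate. It can also be obtained by composing the somewhere condenser of [Zuc07] with the merger of [DW11].

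**Theorem 6.1** (Raz [Raz05]). *For every $\delta>0$ there are $D_0$ and $\alpha>0$ with the following property. For all large $N$ there is a polynomial-time map $\mathrm{Con}:\{0,1\}^N\times[D_0]\to\{0,1\}^w$ with $w\ge\alpha N$. Whenever $Y$ has min-entropy at least $\delta N$ and $u$ is uniform and independent of $Y$, the output $\mathrm{Con}(Y,u)$ is within statistical distance $\delta$ of a distribution of min-entropy $(1-\delta)w$.*

If $\delta\le1/4$ and $N$ is large, then necessarily $w\le2\delta N$. Indeed, on a source that is uniform on $2^{\lceil\delta N\rceil}$ points, the output takes at most $D_02^{\delta N+1}$ values.

### 6.1 Repeated Condensing: Proof of Theorem 1.1

Put $\eta=\varepsilon/8$, and let $m$ be large in terms of $\eta$. We use three ingredients.

- A list $\mathcal L$ from $n$ bits to $\lfloor\eta m\rfloor$ bits that is $(\zeta m,\eta)$-faithful, where $\zeta>0$ depends only on $\eta$.
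- A list $\mathcal L'$ from $n$ bits to $N=Km$ bits that is $(m,\eta)$-faithful, where the integer $K$ depends only on $\eta$. If $n\le N$, we simply pad the input.
- The map $\mathrm{Con}$ on $N$ bits, with $\delta=\min\{\eta^2,\ \eta\zeta/(2K)\}$.

Section 5.3 provides the two lists, each of size $O_\eta(1)\cdot(n/m)^{O(1)}$ with an absolute constant in the exponent.

Let $\tau=2\delta N$, so that $w\le\tau\le\eta\zeta m$. Let $t=\lfloor(1-\eta)m/w\rfloor$. Then $t=O_\eta(1)$ and $tw\ge(1-2\eta)m$. A seed consists of $L\in\mathcal L$, $L'\in\mathcal L'$ and $u_1,\dots,u_t\in[D_0]$, and the corresponding map is
$$\Gamma(x)=\big(Lx,\ \mathrm{Con}(L'x,u_1),\ \dots,\ \mathrm{Con}(L'x,u_t)\big).$$
The output has at most $m$ bits, and the number of seeds is as claimed.

If $|S|>2^m$, then $X$ is a mixture of uniform distributions on sets of size $2^m$. By concavity of entropy, we may therefore assume $k:=\log|S|\le m$. We must show that $\mathbb E\,H(X\mid\Gamma(X))\le\varepsilon k$.

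If $k\le\zeta m$, this follows from the first component alone. So assume $k>\zeta m$, which gives $\tau\le\eta k$.

Fix $L'$, and put $Y=L'X$ and $Z_i=\mathrm{Con}(Y,u_i)$. For given $u_1,\dots,u_t$, let $\sigma_i$ be minus the logarithm of the probability of the realized value of $Y$, conditioned on the realized values of $Z_1,\dots,Z_i$. Since $Y$ is $k$-granular, $\sigma_0\le k$. Also,
$$\sigma_{i-1}-\sigma_i=-\log\Pr[Z_i=z_i\mid Z_{<i}=z_{<i}]\ \ge\ 0,$$
where $z_1,\dots,z_t$ are the realized values. Call round $i$ *wasted* if $\sigma_{i-1}\ge\tau$ and $\sigma_{i-1}-\sigma_i<(1-2\delta)w$.

**Claim 6.2.** *Each round is wasted with probability at most $2\delta$, over $X$ and $u_1,\dots,u_t$.*

*Proof.* Fix $u_{<i}$ and $z_{<i}$, and let $P$ be the conditional law of $Y$. Let $E=\{y:P(y)\le2^{-\tau}\}$. The round can be wasted only if $Y\in E$, so we may assume $P(E)>\delta$. Then $P$ conditioned on $E$ has min-entropy at least $\tau-\log(1/\delta)\ge\delta N$.

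Let $B$ be the set of strings $z$ such that $\Pr_{Y\sim P}[\mathrm{Con}(Y,u)=z]>2^{-(1-2\delta)w}$ for some $u$. Then $|B|\le D_02^{(1-2\delta)w}$. A wasted round has $Y\in E$ and $Z_i\in B$. By Theorem 6.1, this happens with probability at most $\delta+D_02^{-\delta w}\le2\delta$. ∎

By Markov's inequality, the probability that more than $\eta t$ rounds are wasted is at most $2\delta/\eta\le2\eta$. In that event we use the bound $\sigma_t\le k$.

Otherwise, there are two possibilities. Either $\sigma_t<\tau\le\eta k$, or every $\sigma_i$ is at least $\tau$. In the latter case,
$$\sigma_t\ \le\ k-(1-\eta)(1-2\delta)\,tw\ \le\ k-(1-5\eta)m\ \le\ 5\eta k.$$
So $\mathbb E_u\,H(Y\mid Z_1,\dots,Z_t)=\mathbb E\,\sigma_t\le7\eta k$. Averaging also over $L'$ gives
$$\mathbb E\,H(X\mid\Gamma(X))\ \le\ \mathbb E\,H(X\mid L'X)+7\eta k\ \le\ 8\eta k=\varepsilon k.$$

The bound on the number of neighbors follows from $H(\Gamma_s(X))\le\log|\Gamma_s(S)|$. ∎

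### 6.2 Min-Entropy: Proof of Corollary 1.2

Apply Theorem 1.1 with $m=k$ and with $\varepsilon^2$ in place of $\varepsilon$. A source of min-entropy $k$ is a mixture of uniform distributions on sets $S$ of size $2^k$, so it suffices to treat these.

For such a source, $H(X\mid\Gamma_s(X))$ is the expected logarithm of the number of points of $S$ with the same image as $X$. Its average over $s$ is at most $\varepsilon^2k$. By Markov's inequality, that number of points exceeds $2^{\varepsilon k}$ with probability at most $\varepsilon$.

Thus the outputs whose probability exceeds $2^{-(1-\varepsilon)k}$ have total mass at most $\varepsilon$, on average over $s$. Moving their excess mass to other strings gives min-entropy $(1-\varepsilon)k$. ∎

## 7 Lower Bounds on the Degree

We end with two elementary bounds, which show that the dependence on $n/m$ and on $\varepsilon$ can be improved only in the exponent. For $\varepsilon$, this concerns the linear maps of Theorem 1.3 with $k\ge1/\varepsilon$.

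**Proposition 7.1.** *Let $m<n$.*

1. *If $D\le n/m-1$, then any $D$ maps $\{0,1\}^n\to\{0,1\}^m$ are all constant on a common set of size $2^m$.*
2. *If $D\le k$ and $D$ linear maps $\mathbb F_2^n\to\mathbb F_2^m$ satisfy the conclusion of Theorem 1.3, then $D\ge1/\varepsilon$.*

*Proof.* For the first part, the maps together take at most $2^{Dm}$ values. Some common fiber therefore has size at least $2^{n-Dm}\ge2^m$.

For the second part, choose a nonzero vector in the kernel of each map, and let $X$ be uniform on their span. Then $H(X)\le D\le k$, while $H(X\mid L_sX)\ge1$ for every $s$. Hence $\varepsilon D\ge1$. ∎

The span in the second part has at most $2^D$ elements, and each map sends it to a set of at most half its size. A lossless version of our result with constant degree would therefore have to use nonlinear maps.
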